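\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\pr}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{The algorithmic barrier of random $k$-SAT\\ for linear time and sublinear space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A random $k$-SAT formula is satisfiable up to roughly $2^k\log 2$ clauses per variable, but known efficient algorithms find a satisfying assignment only up to roughly $2^k\log k/k$. It is a long-standing conjecture that the smaller density is a true computational barrier. We prove this unconditionally for all algorithms that use linear time and sublinear space. The algorithms may be randomized and non-uniform, and they have adaptive random access to the formula. More precisely, for large $k$ and density at least $(1+\epsilon)2^k\log k/k$, an algorithm with $S=o(n)$ bits of memory needs time $\Omega(n\log(n/S))$, even to come close to a nearly satisfying assignment. At density $(1-\epsilon)2^k\log k/k$, linear time and logarithmic space suffice for that task. We prove the same sharp transition for independent sets in sparse random graphs, where it occurs at half of the optimum.

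The proof uses an overlap gap argument, although the algorithms in question need not be stable. We show that a fast algorithm with small memory can be made to follow a slowly resampled instance with a slowly changing output, if a small fraction of the constraints may be edited along the way. We then show that above the barrier there is no slowly changing sequence of solutions.
\end{abstract}

\section{Introduction}
In many random combinatorial problems, solutions continue to exist well past the point where anyone knows how to find them. A random $k$-SAT formula with $n$ variables and $\alpha n$ clauses is satisfiable with high probability up to $\alpha=2^k\log 2-O(k)$~\cite{AP04}. Coja-Oghlan's algorithm~\cite{CO10} finds a solution up to $\alpha=(1-o_k(1))2^k\log k/k$, which is, to leading order, where the set of solutions shatters~\cite{AC08}. Similarly, a random graph with large average degree $d$ has independent sets of size about $2n\log d/d$~\cite{Fri90}, and the greedy algorithm finds one of half that size. The problem of improving on the factor $1/2$ goes back to Karp~\cite{Kar76}, who posed it for dense graphs. Both thresholds are conjectured to be barriers for all efficient algorithms.

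A proof for all polynomial time algorithms would imply $\mathrm{P}\ne\mathrm{NP}$, so one asks for which classes of algorithms the barriers can be established. The main method is due to Gamarnik and Sudan~\cite{GS17}. They showed that two large independent sets cannot have an intersection of intermediate size, and that a local algorithm run on suitably correlated randomness would produce such a pair. Rahman and Vir\'ag~\cite{RV17} used many sets at once to reach the factor $1/2$ for local algorithms. Interpolating between instances~\cite{CGPR19} led to bounds for low degree polynomials and shallow circuits~\cite{GJW24}, and Wein~\cite{Wei22} reached the factor $1/2$ for low degree polynomials. For random $k$-SAT, Bresler and Huang~\cite{BH22} ruled out local and low degree algorithms above $\kappa^*2^k\log k/k$, where $\kappa^*\approx 4.911$, and conjectured that the right constant is $1$. There are also bounds for online algorithms on dense graphs~\cite{GKW25}.

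Each of these results restricts the way the algorithm works. Either its output is insensitive to small changes of the input, or it commits to decisions before it has seen the input. It is natural to ask whether the barriers can be proved for a class defined only by running time and memory. Such a class has neither property. One pass and $O(\log n)$ bits suffice to hash the whole formula, and the hash can steer all later steps, so that a change in one clause changes the entire output. The algorithm may also perform Gaussian elimination on any part of the instance that fits in its memory.

In this paper we establish both barriers, with the conjectured constants, for all algorithms running in time $O(n)$ and space $o(n)$. We show that above the barrier the time $T$, the space $S$ and the success probability $p$ of any algorithm satisfy
\begin{equation}\label{eq:tradeoff}
S+\log(1/p)\ \ge\ n\exp\big(-C(1+T/n)\big),
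\end{equation}
where $C$ does not depend on $n$ or on the algorithm. Thus linear time requires linear space, and space $n^{0.99}$ requires time $\Omega(n\log n)$. Below the barriers, known local algorithms can be run in linear time and logarithmic space. For $k$-SAT this converse concerns the relaxed notion of a solution used in~\cite{BH22}. Our lower bound covers both the relaxed and the exact notion. The thresholds are therefore sharp to leading order, while we make no such claim for the dependence on $T$ in (\ref{eq:tradeoff}).

Our model is the general branching program, for which earlier lower bound methods do not seem to apply to these problems. The method of Borodin and Cook~\cite{BC82} needs small parts of a correct output to be hard to guess, but here the algorithm may choose among exponentially many correct outputs. The rectangle method of Beame, Jayram and Saks~\cite{BJS01}, Ajtai~\cite{Ajt05}, and Beame, Saks, Sun and Vee~\cite{BSSV03} gives slightly superlinear bounds for problems such as element distinctness and the evaluation of quadratic forms. The time--space bounds for satisfiability obtained by diagonalization~\cite{FLMV05} concern uniform algorithms and worst-case formulas. The closest earlier result is that of Bazzi and Mitter~\cite{BM05}, who showed that a good error-correcting code cannot be encoded in linear time and sublinear space. From these works on branching programs we take the device of cutting a computation into stages, fixing the memory between the stages, and varying the inputs that only a few stages read. This gives two inputs with nearby outputs. For a code that is already a contradiction. For $k$-SAT it is not, since solutions have many other solutions nearby.

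We therefore study where such small moves lead when they are repeated. Join two inputs by an edge if the algorithm succeeds on both and their outputs are close. Our main lemma says that a random point of a typical connected component can be coupled to a fresh random instance so that the two agree almost everywhere. The difficulty is adaptivity: the stages that read a given constraint depend on the input, and change with every move. We handle it by inclusion--exclusion over sets of stages. The lemma lets the output of the algorithm track an interpolation between independent instances in small steps.

It remains to show that solutions cannot track such an interpolation. For independent sets we adapt Wein's argument~\cite{Wei22}. For $k$-SAT we use a first moment computation of the type in~\cite{BH22}, with a different rule for selecting the solutions to which it is applied. They are selected in short groups, and each group starts where the sequence leaves the vicinity of the earlier groups for the last time. This rule gives the constant $1$ in place of $\kappa^*$.

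Section~\ref{sec:prelim} defines the model and states the main result, Theorem~\ref{thm:main}, together with the two theorems behind it. Section~\ref{sec:main} combines them. Section~\ref{sec:walk} constructs slowly changing outputs from an algorithm. Sections~\ref{sec:graph} and~\ref{sec:sat} rule these out, first for independent sets, where the computation is simpler, and then for $k$-SAT.

\section{Preliminaries and main result}\label{sec:prelim}

\paragraph{Random instances}
Logarithms are natural, $\dist$ is the Hamming distance, and w.h.p.\ means with probability tending to $1$ as $n\to\infty$. An \emph{assignment} is an element $\sigma\in\{0,1\}^n$, which we also view as a subset of the set $[n]$ of variables. We consider two sets $\cE$ of \emph{constraints}.
\begin{itemize}
\item For $k$-SAT, $\cE$ is the set of all $(2n)^k$ ordered $k$-tuples of literals. An assignment violates such a clause if it makes all $k$ literals false.
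\item For independent sets, $\cE$ is the set of all $\binom n2$ pairs of elements of $[n]$. An assignment violates such an edge if it contains both endpoints.
\end{itemize}
Fix $\alpha>0$ and put $m=\lfloor\alpha n\rfloor$. An \emph{instance} is an element $x=(x_1,\ldots,x_m)$ of $\Omega=\cE^m$, and a random instance is a uniform element of $\Omega$. The indices $i\in[m]$ are called \emph{slots}. For graphs we write $\alpha=d/2$ and $\Phi=\log d/d$. Put $r=k$ in the first case and $r=2$ in the second. Every constraint involves at most $r$ variables, and a uniform constraint involves any given variable with probability at most $r/n$.

\paragraph{Time and space}
An algorithm may make two kinds of \emph{queries}. A query to a slot $i$ returns $x_i$. A query to a variable $v$ returns all pairs $(i,x_i)$ such that $x_i$ involves $v$. Thus a whole adjacency list or occurrence list is available at unit cost.

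A \emph{branching program} is a finite directed acyclic graph with one source. Every node other than a sink is labelled by a query and has one outgoing arc for each possible answer. An arc may print one element of $[n]$. An input $x$ determines a path from the source to a sink, and the \emph{output} $\sigma(x)$ is the set of elements printed along this path. They may be printed in any order and with repetitions. The program has \emph{time} $T$ if every input follows at most $T$ arcs, and \emph{space} $S\ge1$ if there are at most $2^S$ nodes. An \emph{algorithm} with time $T$ and space $S$ is a probability distribution on such programs.

A random access machine with this read-only input, a write-only output, $S$ bits of working memory and running time $T$ is such an algorithm, with space $S+O(\log (nT))$. Computation between queries is free in our model, and so is repeated access to random bits.

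\paragraph{The barriers and our result}
We say that $\sigma$ \emph{$\nu$-solves} a $k$-SAT instance if it is within distance $n/k^2$ of an assignment that violates at most $\nu m$ of its clauses. A satisfying assignment $\nu$-solves the instance for every $\nu\ge0$.

\begin{theorem}[Main]\label{thm:main}
For every $\epsilon>0$ there are $k_0$ and $d_0$ such that the following holds.
\begin{enumerate}
\item[(i)] Let $k\ge k_0$ and $\alpha\ge(1+\epsilon)2^k\log k/k$. There are $\nu,C>0$ such that, for all large $n$, every algorithm with time $T$ and space $S$ whose output $\nu$-solves a random $k$-SAT instance with probability $p>0$ satisfies (\ref{eq:tradeoff}).
\item[(ii)] Let $d\ge d_0$. There is $C>0$ such that, for all large $n$, every algorithm with time $T$ and space $S$ whose output on a random graph is an independent set of size at least $(1+\epsilon)\Phi n$ with probability $p>0$ satisfies (\ref{eq:tradeoff}).
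\end{enumerate}
In particular, in both cases $S=o(n)$ and $p\ge e^{-S}$ imply $T=\Omega(n\log(n/S))$, while $T=O(n)$ and $S=o(n)$ imply $p\le e^{-\Omega(n)}$.
\end{theorem}

Since very small $p$ is allowed, the theorem also covers algorithms that are given $S$ bits of arbitrary advice about the input: the advice can be guessed. It also holds for the uniform simple graph with $m$ edges, because a random instance has no repeated edge with probability bounded away from zero. The next statement, which follows from known algorithms, shows that $1+\epsilon$ cannot be replaced by $1-\epsilon$.

\begin{proposition}\label{prop:upper}
Fix $\epsilon\in(0,1)$, let $k$ and $d$ be sufficiently large, and fix $\nu>0$. There are algorithms with time $O(n)$ and space $O(\log n)$ that w.h.p.\ $\nu$-solve random $k$-SAT at $\alpha=(1-\epsilon)2^k\log k/k$, and that w.h.p.\ output an independent set of size at least $(1-\epsilon)\Phi n$ in the random graph.
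\end{proposition}

\paragraph{Walks of solutions}
Fix an integer $q\ge1$. Split $[m]$ into sets $U_1,\ldots,U_q$ of size at most $\lceil m/q\rceil$, and extend the indexing to all integers by $U_{t+q}=U_t$. The \emph{interpolation with period $q$} is the following sequence of instances. The first one, $Z^0$, is uniform. For $t\ge1$, $Z^t$ is obtained from $Z^{t-1}$ by replacing the constraints in the slots of $U_t$ with fresh independent uniform ones. Each sampled constraint is thus in use at no more than $q$ consecutive times.

A \emph{$\beta$-walk of duration $L$} is a sequence of \emph{entries} $(\sigma_0,t_0),\ldots,(\sigma_J,t_J)$, each consisting of an assignment and an integer time, such that
\[
t_0=0,\qquad t_J=L,\qquad t_{j+1}-t_j\in\{0,1\},\qquad \dist(\sigma_j,\sigma_{j+1})\le\beta n .
\]
There is no bound on $J$. A sequence of entries is \emph{$\nu$-feasible} if, for each of its entries $(\sigma,t)$, the assignment $\sigma$ violates at most $\nu m$ constraints of $Z^t$. Our first ingredient is the following form of the overlap gap property.

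\begin{theorem}\label{thm:gap}
For every $\epsilon>0$ there are $k_0$ and $d_0$ such that the following holds.
\begin{enumerate}
\item[(i)] Consider $k$-SAT with $k\ge k_0$ and $\alpha\ge(1+\epsilon)2^k\log k/k$, and let $\beta=3/k^2$. There are $\nu>0$ and an integer $N\ge1$ such that, for every fixed period $q$, w.h.p.\ there is no $\nu$-feasible $\beta$-walk of duration $Nq$.
\item[(ii)] Consider graphs with $d\ge d_0$. There are $\beta,\nu>0$ and an integer $N\ge1$ such that, for every fixed period $q$, w.h.p.\ there is no $\nu$-feasible $\beta$-walk of duration $Nq$ all of whose sets have size at least $(1+\epsilon)\Phi n$.
\end{enumerate}
\end{theorem}

\paragraph{Walks from algorithms}
Our second ingredient makes no reference to the problem being solved. The set $\cG$ below is arbitrary, and of the constraints we use only the two properties of $r$ stated above.

\begin{theorem}\label{thm:walk}
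Fix $r$, $\alpha$, a number $\nu\in(0,1)$ and an integer $N\ge1$. Put $q=\lceil4/\nu\rceil$ and $L=Nq$. There is $C>0$ such that the following holds for all large $n$. Suppose that a branching program has time $T$ and space $S$, that $\cG\subset\Omega$ has probability at least $p>0$, and that (\ref{eq:tradeoff}) fails. Then, with probability at least $1/2$ over the interpolation with period $q$, there are inputs $x^0,\ldots,x^J\in\cG$ and times $t_0,\ldots,t_J$ such that the entries $(\sigma(x^j),t_j)$ form a $\nu$-walk of duration $L$ and
\[
\dist(x^j,Z^{t_j})\le\nu m\qquad\text{for all }j.
\]
\end{theorem}

The theorem does not assert that the outputs on $Z^t$ and $Z^{t+1}$ are close. That is false in general, and the instances $Z^t$ need not even belong to $\cG$. The program is run on nearby inputs chosen for the purpose, and there may be exponentially many of them.

\section{Proofs of Theorem~\ref{thm:main} and Proposition~\ref{prop:upper}}\label{sec:main}

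\begin{proof}[Proof of Theorem~\ref{thm:main}]
For (i), let $\nu_0$ and $N$ be given by Theorem~\ref{thm:gap}(i). Put $\nu=\min\{\nu_0/2,1/k^2\}$ and take $q$ and $C$ from Theorem~\ref{thm:walk}. Suppose that an algorithm violates (\ref{eq:tradeoff}). By averaging, one of its programs $\nu$-solves every instance in a set $\cG$ of probability at least $p$. For $x\in\cG$ choose $\tau(x)$ within distance $n/k^2$ of $\sigma(x)$ that violates at most $\nu m$ clauses of $x$.

With probability at least $1/2$ there are $x^j$ and $t_j$ as in Theorem~\ref{thm:walk}. Then $\tau(x^j)$ violates at most $2\nu m\le\nu_0m$ clauses of $Z^{t_j}$, and
\[
\dist(\tau(x^j),\tau(x^{j+1}))\le 2n/k^2+\nu n\le 3n/k^2 .
\]
So the entries $(\tau(x^j),t_j)$ form a $\nu_0$-feasible $(3/k^2)$-walk of duration $Nq$. For large $n$ this contradicts Theorem~\ref{thm:gap}(i).

For (ii), take $\beta,\nu_0,N$ from Theorem~\ref{thm:gap}(ii). Apply Theorem~\ref{thm:walk} with $\nu=\min\{\beta,\nu_0,1/2\}$, and with $\cG$ the set of inputs on which the chosen program succeeds. The entries $(\sigma(x^j),t_j)$ themselves then form a walk of the kind that Theorem~\ref{thm:gap}(ii) excludes.
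\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
A local algorithm decides the value of each variable from its neighborhood of constant radius in the instance, decorated with i.i.d.\ random labels. We use two known results. By the achievability theorem of Bresler and Huang~\cite[Section 2]{BH22}, for large $k$ and $\alpha=(1-\epsilon)2^k\log k/k$ there is a local algorithm whose output is w.h.p.\ within distance $n/(2k^2)$ of an assignment violating $o(m)$ clauses. By Rahman and Vir\'ag~\cite[Section 4]{RV17}, for large $d$ there is a local algorithm for independent sets that selects the root of the Poisson$(d)$ Galton--Watson tree with probability at least $(1-\epsilon/2)\Phi$. In both models the empirical distribution of neighborhoods of any fixed radius converges in probability to that of the corresponding Galton--Watson tree. Hence the second algorithm w.h.p.\ selects at least $(1-3\epsilon/4)\Phi n$ vertices of the random graph.

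Make the labels part of the random choice of the program. For $v=1,\ldots,n$ in turn, explore the neighborhood of $v$. Give up if it is not a tree or contains more than $D$ variables and constraints. Otherwise print $v$ if the local algorithm gives it the value $1$. For constant $D$ this takes time $O(n)$ and space $O(\log n)$. By the same convergence, if $D$ is large then w.h.p.\ we give up on at most $n/(2k^2)$ variables, respectively $\epsilon\Phi n/4$ vertices. Since omitting vertices preserves independence, both claims follow.
\end{proof}

\section{Proof of Theorem~\ref{thm:walk}}\label{sec:walk}

We begin with the parameters. Assume that $n$ is large, so that in particular $m\ge\alpha n/2$. Put $\eta=\nu/(4(L+q))$ and choose a constant $\gamma>0$ so small that
\begin{equation}\label{eq:gamma}
\gamma\le\eta\alpha/16,\qquad r\gamma\le\eta/8,\qquad 2^{1+\alpha}(r\gamma)^{\eta\alpha/16}\le e^{-1}.
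\end{equation}
Define
\[
z=\Big\lfloor\frac{T}{\gamma n}\Big\rfloor+1,\qquad \ell=(2r+1)z,\qquad B=\lceil4\ell/\nu\rceil,\qquad s=B\big(S+\log(1/p)\big).
\]
Then $B\le C_0(1+T/n)$ for a constant $C_0$. We can therefore choose a constant $C$ such that $B\,9^Be^{-C(1+T/n)}\le\min\{1/2,\eta^2\alpha/16\}$ for all $T$ and $n$. The failure of (\ref{eq:tradeoff}) now gives
\begin{equation}\label{eq:s}
B\le s\le n/2,\qquad 3^B\sqrt{2ms}\le\eta m/2 .
\end{equation}

Next we cut the computation into $B$ stages. Given an input, let $c_0$ and $c_B$ be the first and last nodes of its path. For $0<b<B$, let $c_b$ be the first node of the path by which $b\lceil n/B\rceil$ distinct elements have been printed, or the last node if this never happens. Stage $b$ is the part of the path from $c_{b-1}$ to $c_b$. In each stage at most $\lceil n/B\rceil$ elements are printed for the first time.

There are at most $2^{BS}$ possible sequences $(c_1,\ldots,c_B)$. Fix one that is most frequent on $\cG$, and let $A\subset\cG$ be the set of inputs in $\cG$ that produce it. Then
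\begin{equation}\label{eq:A}
|A|\ge p\,2^{-BS}|\Omega|\ge e^{-s}|\Omega| .
\end{equation}
Let $\cT_b$ be the decision tree that starts the program at $c_{b-1}$ and runs it until it reaches $c_b$ or a sink. This tree is defined on all of $\Omega$. On inputs in $A$ it performs stage $b$, so on such inputs the $B$ trees make at most $T$ queries in total. The \emph{transcript} of a tree is its sequence of queries and answers.

\begin{lemma}\label{lem:close}
Let $F\subset[B]$ with $|F|\le\ell$. If $x,y\in A$ and every tree $\cT_b$ with $b\notin F$ has the same transcript on $x$ and $y$, then $\dist(\sigma(x),\sigma(y))\le\nu n$.
\end{lemma}

\begin{proof}
A stage outside $F$ prints the same elements on both inputs. So every element of $\sigma(x)\setminus\sigma(y)$ is first printed, on input $x$, by a stage in $F$. There are at most $\ell\lceil n/B\rceil\le2\ell n/B\le\nu n/2$ such elements. The same bound holds for $\sigma(y)\setminus\sigma(x)$.
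\end{proof}

For $U\subset[m]$, join $x,y\in A$ by an edge if they agree outside $U$ and $\dist(\sigma(x),\sigma(y))\le\nu n$. We call the connected components of this graph \emph{$U$-components}. The following lemma is the main step. It says that on the slots in $U$ a typical component is almost as random as a fresh instance.

\begin{lemma}\label{lem:component}
Fix $U\subset[m]$. For every $U$-component $K$ there is a coupling of a uniform $Y\in K$ and a uniform $W\in\cE^U$, with cost $\kappa(K)=\E\dist(Y_U,W)$, such that
\[
\sum_K\frac{|K|}{|A|}\,\kappa(K)\le\eta m .
\]
\end{lemma}

\begin{proof}
Let $X$ be uniform on $A$, let $K(X)$ be its component, and let $X'$ be uniform on $\Omega$ and independent of $X$.

\emph{Step 1: the coupling.} Let $\mu_i(\cdot\mid K,y_{<i})$ be the law of the $i$th coordinate of a uniform element of $K$, given that its earlier coordinates are $y_{<i}$. We use Marton's sequential coupling~\cite{Mar86}. Generate $Y_1,\ldots,Y_m$ in order from these laws. For $i\in U$, conditionally on everything generated so far, couple $Y_i$ maximally with a uniform $W_i\in\cE$. Then $Y$ and $W$ have the required distributions. The conditional probability that $Y_i\ne W_i$ is the total variation distance between $\mu_i(\cdot\mid K,Y_{<i})$ and the uniform law.

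Let $g_i(e\mid K,y_{<i})$ be $1$ if $\mu_i(e\mid K,y_{<i})>1/|\cE|$ and $0$ otherwise. If no element of $K$ begins with $y_{<i}$, let it be $0$. The total variation distance above is the difference between the means of $g_i$ under the two laws. Therefore
\begin{equation}\label{eq:cost}
\sum_K\frac{|K|}{|A|}\kappa(K)=\sum_{i\in U}\E\Delta_i,
\end{equation}
where
\[
\Delta_i=g_i(X_i\mid K(X),X_{<i})-g_i(X'_i\mid K(X),X_{<i})\in[-1,1].
\]
Let $R_i\subset[B]$ be the set of those $b$ for which $\cT_b$, \emph{run on input $X$}, queries the slot $i$, or a variable of $X_i$, or a variable of $X'_i$. We split the sum in (\ref{eq:cost}) according to the size of $R_i$.

\emph{Step 2: few of the sets $R_i$ are large.} Call a slot or a variable \emph{popular} if more than $z$ trees query it on input $X$. There are at most $T/z\le\gamma n$ popular slots and variables. If $|R_i|>\ell=(2r+1)z$, then $i$ is popular, or $X_i$ involves a popular variable, or $X_i'$ does.

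The first case occurs for at most $\gamma n\le\eta m/8$ slots. By independence, the third has probability at most $r\gamma\le\eta/8$ for each slot. For the second, consider the event that some set of at most $\gamma n$ variables meets the constraints in more than $\eta m/8$ slots. For a uniform instance its probability is at most $2^n2^m(r\gamma)^{\eta m/8}\le e^{-n}$, by (\ref{eq:gamma}). By (\ref{eq:s}) and (\ref{eq:A}), its probability for $X$ is at most $e^{s-n}\le e^{-n/2}\le\eta/8$. Adding up,
\begin{equation}\label{eq:large}
\sum_{i\in U}\pr(|R_i|>\ell)\le\eta m/2 .
\end{equation}

\emph{Step 3: a fixed small set of stages.} Fix $F\subset[B]$ with $|F|\le\ell$ and put $\Sigma_F=\sum_{i\in U}\Delta_i\one\{R_i\subset F\}$. We claim that
\begin{equation}\label{eq:fixedF}
|\E\Sigma_F|\le\sqrt{2ms}.
\end{equation}
Partition $\Omega$ into \emph{cells}. Two inputs lie in the same cell if they agree outside $U$ and give the same transcript to every tree $\cT_b$ with $b\notin F$. Fix a cell $\Gamma$ that meets $A$. By Lemma~\ref{lem:close}, $\Gamma\cap A$ is contained in a single component $K$.

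Let $Q$ be the set of variables queried in the transcripts that define $\Gamma$, and let $\cE_Q$ be the set of constraints involving no variable of $Q$. Call a slot \emph{free} if it belongs to $U$, is not queried in these transcripts, and does not appear in the answer to any of their variable queries. The cell $\Gamma$ is a product set: the free slots range independently over $\cE_Q$, and all other slots are fixed. Moreover, when $X\in\Gamma$, we have $R_i\subset F$ for a slot $i\in U$ exactly when $i$ is free and $X_i'\in\cE_Q$. So on the event $X\in\Gamma$ we have $\Sigma_F=f(X,X')$, where
\[
f(y,y')=\sum_{i\text{ free}}\big(g_i(y_i\mid K,y_{<i})-g_i(y'_i\mid K,y_{<i})\big)\one\{y'_i\in\cE_Q\}.
\]
Here $K$ is fixed, so $f$ is defined on all of $\Gamma\times\Omega$.

Let $(y,y')$ be uniform on $\Gamma\times\Omega$ and let $i$ be free. Given $(y_{<i},y'_{<i})$ and the event $y_i'\in\cE_Q$, both $y_i$ and $y_i'$ are uniform on $\cE_Q$. The terms of $f$ are therefore martingale differences with values in $[-1,1]$. By Hoeffding's lemma, $\E e^{\theta f(y,y')}\le e^{\theta^2m/2}$ for every real $\theta$.

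Given $X\in\Gamma$, the law of $(X,X')$ has density at most $|\Gamma|/|\Gamma\cap A|$ with respect to the law of $(y,y')$. Jensen's inequality gives
\[
\theta\,\E[\Sigma_F\mid X\in\Gamma]\le\log\frac{|\Gamma|}{|\Gamma\cap A|}+\frac{\theta^2m}2 .
\]
Average over the cells that meet $A$, with weights $|\Gamma\cap A|/|A|$. By concavity of the logarithm, the average of the first term on the right is at most $\log(|\Omega|/|A|)\le s$. Thus $\theta\E\Sigma_F\le s+\theta^2m/2$. Taking $\theta=\pm\sqrt{2s/m}$ proves (\ref{eq:fixedF}).

\emph{Step 4: inclusion--exclusion.} For every $R\subset[B]$,
\[
\one\{R_i=R\}=\sum_{F\subset R}(-1)^{|R\setminus F|}\one\{R_i\subset F\}.
\]
There are $3^B$ pairs $F\subset R\subset[B]$, and $|R|\le\ell$ implies $|F|\le\ell$. Hence (\ref{eq:fixedF}) and (\ref{eq:s}) give
\[
\sum_{i\in U}\E\big[\Delta_i\one\{|R_i|\le\ell\}\big]
=\sum_{|R|\le\ell}\ \sum_{F\subset R}(-1)^{|R\setminus F|}\,\E\Sigma_F
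\le3^B\sqrt{2ms}\le\eta m/2 .
\]
Together with (\ref{eq:cost}) and (\ref{eq:large}), this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:walk}]
We construct pairs $(X^t,Z^t)\in A\times\Omega$ for $-q\le t\le L$. Let $X^{-q}$ be uniform on $A$ and let $Z^{-q}$ be any fixed instance. Given the pairs up to time $t-1$, let $K$ be the $U_t$-component of $X^{t-1}$, and draw $(Y,W)$ from the coupling of Lemma~\ref{lem:component} for $K$. Put $X^t=Y$, and obtain $Z^t$ from $Z^{t-1}$ by writing $W$ in the slots of $U_t$.

The components partition $A$, so by induction every $X^t$ is uniform on $A$. At every step $W$ is uniform given the past, and by time $0$ all slots have been overwritten. Hence $Z^0,\ldots,Z^L$ is distributed exactly as the interpolation with period $q$.

Let $D_t$ be the number of slots of $U_t$ in which $X^t$ and $Z^t$ differ. Lemma~\ref{lem:component} gives $\E D_t\le\eta m$. By Markov's inequality and the choice of $\eta$, with probability at least $1/2$,
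\[
\sum_{t=-q+1}^{L}D_t\le\nu m/2 .
\]
Assume that this happens. Step $t$ changes neither sequence outside $U_t$, so for $t\ge0$ we have $\dist(X^t,Z^t)=D_{t-q+1}+\dots+D_t\le\nu m/2$.

Start the required sequence with the input $X^0$ and time $0$. For $t=1,\ldots,L$, append a path from $X^{t-1}$ to $X^t$ inside their common $U_t$-component, and give all its inputs the time $t$. These inputs lie in $A\subset\cG$, and consecutive outputs are within distance $\nu n$. An input with time $t$ agrees with $X^t$ outside $U_t$. Its distance from $Z^t$ is therefore at most $\lceil m/q\rceil+\nu m/2\le\nu m$.
\end{proof}

\section{Theorem~\ref{thm:gap}: Case of independent sets}\label{sec:graph}

In both cases of Theorem~\ref{thm:gap} we select a bounded number of entries from a walk and apply a first moment bound to the selection. We first state this bound in a form that serves both. We may assume throughout that $\epsilon\le1$.

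A \emph{list of length $N$} is a sequence of entries $(\tau_1,u_1),\ldots,(\tau_N,u_N)$ with $0\le u_1\le\dots\le u_N$. Let $E_j\subset\cE$ be the set of constraints that are violated by $\tau_j$, but by no $\tau_i$ with $i<j$ and $u_j-u_i<q$. Put $w_j=|E_j|/|\cE|$. The \emph{weight} of the list is $w_1+\dots+w_N$.

\begin{lemma}\label{lem:moment}
Fix $\alpha$, $N$, and constants $H,w>0$ with $H<\alpha w$. There is $\nu>0$, depending only on these, such that the following holds for every period $q$. Given a deterministic family of at most $e^{Hn+o(n)}$ lists of length $N$, each of weight at least $w$, w.h.p.\ none of them is $\nu$-feasible.
\end{lemma}

\begin{proof}
Fix a list in the family. Call a slot $a$ \emph{clean} if $Z_a^{u_j}\notin E_j$ for all $j$. Group the indices $j$ according to which independent sample occupies slot $a$ at time $u_j$. Within a group the times differ by less than $q$, so the sets $E_j$ are disjoint. The probability that $a$ is clean is thus
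\[
\prod_{\text{groups }G}\Big(1-\sum_{j\in G}w_j\Big)\le e^{-w},
\]
and different slots are independent. If the list is $\nu$-feasible, then at most $N\nu m$ slots are not clean. For $N\nu\le1/2$ this has probability at most $\exp\big(m\,h(N\nu)-(1-N\nu)mw\big)$, where $h$ is the binary entropy function. Choose $\nu$ so small that $\alpha\big((1-N\nu)w-h(N\nu)\big)>H$, and take a union bound.
\end{proof}

The times in our lists will be at most $Nq$, so they contribute only a constant factor to the size of a family. To count assignments we use the standard bound
\begin{equation}\label{eq:count}
\#\{D\subset V:\ |D|\le a\}\le(eb/a)^a\qquad\text{whenever }|V|\le b\text{ and }0<a\le b .
\end{equation}

We now prove Theorem~\ref{thm:gap}(ii). The selection rule is that of Wein~\cite{Wei22}, supplemented by a time limit. Put
\[
\delta=\epsilon/4,\qquad\beta=\delta^2\Phi,\qquad N=1+\lceil4/\delta^2\rceil,
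\]
and assume that $\log d>3N^2$. In particular $e/(\delta\Phi)\le d$.

First we dispose of very large sets. By (\ref{eq:count}) there are at most $\exp(3\Phi n\log d+o(n))$ sets of size $\lceil3\Phi n\rceil$. For large $n$, a list of length one formed from such a set has weight at least $8\Phi^2$, and $\alpha\cdot8\Phi^2=4\Phi\log d$. By Lemma~\ref{lem:moment}, if $\nu$ is small, then w.h.p.\ no $\nu$-feasible walk of duration $Nq$ contains a set of size $3\Phi n$ or more.

Now take any $\beta$-walk of duration $Nq$, feasible or not, whose sets have sizes between $(1+\epsilon)\Phi n$ and $3\Phi n$. Let $(\tau_1,u_1)$ be its first entry. For $j=2,\ldots,N$, put $V=\tau_1\cup\dots\cup\tau_{j-1}$. Let $(\tau_j,u_j)$ be the first entry $(\sigma,t)$ after the previously selected one for which
\[
\text{(a)}\quad|\sigma\setminus V|\ge\delta\Phi n\qquad\text{or}\qquad\text{(b)}\quad t=u_{j-1}+q .
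\]
By induction $u_{j-1}\le(j-2)q$, so the walk reaches the time in (b) and such an entry exists. Consider the family of all lists that arise in this way.

The entry just before $(\tau_j,u_j)$ in the walk does not satisfy (a). Hence
\[
|\tau_j\setminus V|\le\delta\Phi n+\beta n=\delta(1+\delta)\Phi n .
\]
There are at most $2^{3N\Phi n}$ choices for $\tau_j\cap V$. Using (\ref{eq:count}) for $\tau_1$ and for each $\tau_j\setminus V$, we find that the family has at most $e^{Hn+o(n)}$ members, where
\[
H=3\Phi\log d+(N-1)\big(\delta(1+\delta)\Phi\log d+3N\Phi\big).
\]

If (a) holds for $\tau_j$, then $E_j$ contains every pair with one endpoint in $\tau_j\setminus V$ and the other in $\tau_j\cap V$. Since $|\tau_j\cap V|\ge(1+4\delta-\delta(1+\delta))\Phi n\ge(1+2\delta)\Phi n$, we get $w_j\ge2\delta(1+2\delta)\Phi^2$. If (b) holds, then $E_j$ contains every pair inside $\tau_j$, and for large $n$ we get $w_j\ge\Phi^2\ge2\delta(1+2\delta)\Phi^2$. So every list in the family has weight at least $w$, where
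\[
\alpha w=(N-1)\,\delta(1+2\delta)\,\Phi\log d .
\]
Finally,
\[
\alpha w-H\ge\Phi\Big(\big((N-1)\delta^2-3\big)\log d-3N^2\Big)\ge\Phi\big(\log d-3N^2\big)>0 .
\]
By Lemma~\ref{lem:moment}, for a small $\nu$ that does not depend on $q$, w.h.p.\ no list in the family is $\nu$-feasible. A $\nu$-feasible walk would give a $\nu$-feasible list, so Theorem~\ref{thm:gap}(ii) follows. \qed

\section{Theorem~\ref{thm:gap}: Case of random $k$-SAT}\label{sec:sat}

Put $\delta=\epsilon/8$ and $\lambda=\log k$, and let
\[
M=\lceil\lambda^2\rceil,\qquad N=k(M+1),\qquad\rho=3\lambda/k,\qquad\rho'=\sqrt\lambda/k .
\]
Throughout, $k$ is sufficiently large in terms of $\delta$. In particular $N\le k^2$ and $\beta=3/k^2\le\delta^2/k\le\rho'$.

The idea is as follows. Flipping $\delta n/k$ new variables has entropy about $\delta\lambda n/k$ and adds weight about $\delta2^{-k}$. After multiplication by $\alpha n$, the weight exceeds the entropy precisely when $\alpha>2^k\lambda/k$. However, a walk may also flip variables that it has flipped before. We keep the entropy of these flips negligible by working in short epochs, and we separate the epochs so that their weights add up.

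\paragraph{Selecting the list}
Take any $\beta$-walk of duration $Nq$. We select $k$ \emph{epochs}, each consisting of a \emph{leader} and then $M$ \emph{followers}. Call two entries $(\sigma,t)$ and $(\sigma',t')$ \emph{close} if $\dist(\sigma,\sigma')\le\rho n$ and $|t-t'|<q$.

The first leader is the first entry of the walk. Each later leader is the \emph{last} entry of the walk that is close to some entry selected so far. It does not precede the most recently selected entry, since that entry is close to itself. The two may coincide. By this choice,
\begin{equation}\label{eq:exit}
\text{no entry after a leader is close to an entry selected in an earlier epoch.}
\end{equation}

To select a follower, let $P$ be the set of assignments selected so far in the current epoch, and let $u$ be the time of the most recently selected entry. Let $V$ be the set of variables on which the members of $P$ do not all agree. For an assignment $\sigma$, let $D(\sigma)$ be the set of variables outside $V$ on which $\sigma$ differs from their common value. The follower is the first entry $(\sigma,t)$ after the most recently selected one that satisfies at least one of the following:
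\begin{enumerate}
\item[(a)] $|D(\sigma)|\ge\delta n/k$;
\item[(b)] $\dist(\sigma,\sigma')\ge\rho'n$ for every $\sigma'\in P$;
\item[(c)] $t=u+q$.
\end{enumerate}
Every selection, of a leader or of a follower, advances the time by at most $q$. So the time in (c) is always reached, and we obtain a list of length $N$. Consider the family of all lists obtained in this way from $\beta$-walks of duration $Nq$.

\paragraph{Counting the lists}
The first leader has at most $2^n$ possible assignments. Each later leader is within distance $\rho n$ of an earlier selection. By (\ref{eq:count}) and $e/\rho\le k$, it has at most $N\exp(3\lambda^2n/k)$ possible assignments.

Let $(\sigma,t)$ be a follower. The entry just before it in the walk satisfies neither (a) nor (b). This is also true when that entry is the most recently selected one, whose assignment belongs to $P$. Therefore
\[
|D(\sigma)|\le\delta(1+\delta)n/k,\qquad\text{and}\qquad\dist(\sigma,\sigma')\le2\rho'n\ \text{ for some }\sigma'\in P .
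\]
Selecting $\sigma$ replaces $V$ by $V\cup D(\sigma)$, and $V$ is empty at the start of an epoch. Hence $|V|\le Mn/k$ at all times. The assignment $\sigma$ is determined by $\sigma'$, by $D(\sigma)$, and by the subset of $V$ on which $\sigma$ and $\sigma'$ differ. By (\ref{eq:count}), the number of possibilities is at most
\[
N\exp\Big(\frac nk\Big[\delta(1+\delta)\log\frac{ek}\delta+2\sqrt\lambda\,\log(eM)\Big]\Big)\le N\exp\Big(\delta(1+2\delta)\frac{\lambda n}k\Big).
\]
The last inequality holds for large $k$ because $\sqrt\lambda\log(eM)=o(\lambda)$. There are $k$ leaders and $kM$ followers, so the family has at most $e^{Hn+o(n)}$ members, where
\begin{equation}\label{eq:Hsat}
H=\log2+3\lambda^2+M\delta(1+2\delta)\lambda .
\end{equation}

\paragraph{The weight of a list}
Let $(\tau_j,u_j)$ be a follower. A uniform clause is violated by $\tau_j$ with probability $2^{-k}$. Condition on this event. The $k$ variables of the clause are then still independent and uniform. Another assignment $\sigma'$ violates the clause exactly when it agrees with $\tau_j$ on all of them, which has conditional probability
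\[
\big(1-\dist(\tau_j,\sigma')/n\big)^k .
\]

Consider first the entries $(\tau_i,u_i)$ of earlier epochs with $u_j-u_i<q$. By (\ref{eq:exit}) each of them has $\dist(\tau_i,\tau_j)>\rho n$. The conditional probability that one of them violates the clause is at most $Ne^{-3\lambda}\le1/k$.

Consider next the current epoch, with $P$ and $D$ as they were when $\tau_j$ was selected. If (a) holds, a member of $P$ can violate the clause only if the clause avoids $D(\tau_j)$. This has conditional probability at most $e^{-\delta}$. If (b) holds, the conditional probability that some member of $P$ violates it is at most $Me^{-\sqrt\lambda}\le e^{-\delta}$. If (c) holds, no earlier entry appears in the definition of $E_j$. In all cases
\[
w_j\ge2^{-k}\big(1-e^{-\delta}-1/k\big).
\]
We have $1-e^{-\delta}\ge\delta(1-\delta/2)$, and $(1+8\delta)(1-\delta/2)\ge1+7\delta$ because $\delta\le1/8$. Since $\alpha\ge(1+8\delta)2^k\lambda/k$, it follows that $\alpha w_j\ge\delta(1+6\delta)\lambda/k$ for large $k$. Summing over the $kM$ followers, every list in the family has weight at least $w$, where
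\[
\alpha w=M\delta(1+6\delta)\lambda .
\]
Comparing with (\ref{eq:Hsat}) gives
\[
\alpha w-H\ge4\delta^2\lambda^3-3\lambda^2-\log2>0
\]
for large $k$. By Lemma~\ref{lem:moment} there is $\nu>0$, independent of $q$, such that w.h.p.\ no list in the family is $\nu$-feasible. Hence w.h.p.\ no $\beta$-walk of duration $Nq$ is $\nu$-feasible. This proves Theorem~\ref{thm:gap}(i). \qed

\end{document}
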